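\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\renewcommand{\P}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\aut}{\operatorname{Aut}}

\begin{document}

\title{Quasi-isometric rigidity of RAAG's without star-rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the right-angled Artin group of a finite graph $\Ga$. When $\out(G)$ is finite, we prove that all finitely generated groups quasi-isometric to $G$ are commensurable to $G$ if and only if $\Ga$ has no induced 4-cycle. This removes the star-rigidity hypothesis from a theorem of Huang. We also replace the finiteness of $\out(G)$ by a weaker condition, which allows both transvections and partial conjugations. For arbitrary $\Ga$, we prove that all uniform lattices on the universal cover of the Salvetti complex are commensurable up to conjugation if and only if $\Ga$ has no induced 4-cycle. The proofs divide out a group generated by rotations, which leaves a locally finite hyperbolic complex to which theorems of Agol and Shepherd apply.
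\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}
Two groups are \textit{commensurable} if they have isomorphic subgroups of finite index. Call a finitely generated group \textit{rigid} if it is commensurable to every finitely generated group quasi-isometric to it. The classical examples are free groups and free abelian groups. Both are \textit{right-angled Artin groups} (RAAG's): the RAAG $G(\Ga)$ of a finite simplicial graph $\Ga$ has a generator for each vertex and a commutation relation for each edge.

\begin{que}[\cite{H18}; see also \cite{HK}]\label{question}
Which RAAG's are rigid?
\end{que}

The groups $F_m\times\Z^n$ are rigid \cite{Whyte}, and so are free products of free abelian groups \cite{BJN}. The RAAG of a tree of diameter at least 3 is not \cite{BN}. Building on \cite{BKS,H17,HK}, Huang proved in \cite[Theorem 1.2]{H18} that $G(\Ga)$ is rigid under three hypotheses:
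\begin{itemize}
\item $\Ga$ is \textit{star-rigid}, that is, no non-trivial automorphism of $\Ga$ is the identity on the closed star of a vertex;
\item $\Ga$ has no induced 4-cycle;
\item $\out(G(\Ga))$ is finite.
\end{itemize}
He also proved that the second hypothesis is necessary. In this paper we remove the first and weaken the third.

The closest later result is due to Shepherd \cite{Sh}. Let $X(\Ga)$ be the universal cover of the Salvetti complex of $G(\Ga)$. Without assuming star-rigidity, Shepherd showed that a uniform lattice in $\aut(X(\Ga))$ is commensurable to $G(\Ga)$ up to conjugation exactly when its convex subgroups are separable. This leaves the separability to be proved. Moreover, a group quasi-isometric to $G(\Ga)$ need not act geometrically on $X(\Ga)$ at all \cite{HK}. For certain RAAG's with infinite outer automorphism group, Huang \cite{H25} proved that quasi-isometry implies commensurability when the other group is also a RAAG. As far as we know, the theorem of \cite{H18} has not been improved for arbitrary finitely generated groups; it appears with all three hypotheses in \cite{HH,BBP}.

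\subsection{Main results}
For a vertex $v$ of a graph, $lk(v)$ is the set of its neighbours and $St(v)=lk(v)\cup\{v\}$. Let $[v]$ be the set of vertices $u$ with $St(u)=St(v)$. A set of vertices is a \textit{minimal separator} if its complement is disconnected, while the complement of each of its proper subsets is connected.

\begin{thm}\label{main}
Let $\Ga$ be a finite connected graph. Assume that
\begin{enumerate}
\item $\Ga$ has no induced 4-cycle;
\item $St(v)\setminus[v]$ is a minimal separator for every vertex $v$.
\end{enumerate}
Then $G(\Ga)$ is rigid.
\end{thm}

By \cite{Ser,Lau}, $\out(G(\Ga))$ is finite exactly when no $\Ga\setminus St(v)$ is disconnected and there is no inclusion $lk(u)\subset St(v)$ with $u\ne v$. Suppose this holds and $\Ga$ has at least two vertices. Then $[v]=\{v\}$, the link of $v$ is non-empty, and each of its vertices has a neighbour in the connected graph $\Ga\setminus St(v)$. So $\Ga$ is connected and satisfies (2). Together with \cite[Theorem 1.3]{H18} and the rigidity of $\Z$, this settles Question~\ref{question} for finite outer automorphism groups.

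\begin{cor}\label{finite out}
Suppose $\out(G(\Ga))$ is finite. Then $G(\Ga)$ is rigid if and only if $\Ga$ has no induced 4-cycle.
\end{cor}

\begin{example}
Theorem~\ref{main} applies to the following graphs, none of which is covered by \cite{H18}.
\begin{enumerate}
\item The Petersen graph. Here $\out(G(\Ga))$ is finite, but every closed star is fixed pointwise by an involution.
\item Two or more cycles of arbitrary lengths $\ge5$, glued along a common path with two edges. Here $\out(G(\Ga))$ contains partial conjugations of infinite order.
\item Any graph obtained from one satisfying (1) and (2) by replacing its vertices with cliques, not all of size one. Here $\out(G(\Ga))$ contains transvections.
\end{enumerate}
\end{example}

For lattices we obtain a complete answer, valid for every graph.

\begin{thm}\label{lattice}
For a finite graph $\Ga$ the following are equivalent.
\begin{enumerate}
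\item $\Ga$ has no induced 4-cycle.
\item Every uniform lattice in $\aut(X(\Ga))$ has a finite index subgroup which is conjugate in $\aut(X(\Ga))$ to a finite index subgroup of $G(\Ga)$.
\end{enumerate}
\end{thm}

The implication $(2)\Rightarrow(1)$ follows from \cite[Theorem 1.8]{H18}. The implication $(1)\Rightarrow(2)$ was proved for star-rigid graphs in \cite[Theorem 1.5]{H18}. Theorem~\ref{lattice} answers \cite[Question 1.8]{Sh} for the complexes $X(\Ga)$.

Horbez and Huang \cite[Theorem 1]{HH} showed that a group $H$ as in the next statement is finitely generated and quasi-isometric to $G(\Ga)$. So star-rigidity can be removed from their superrigidity theorem as well.

\begin{cor}
Suppose $\out(G(\Ga))$ is finite and $\Ga$ has no induced 4-cycle. Let $H$ be a countable group whose finite subgroups have bounded order. If there is an $(L^1,L^0)$-measure equivalence coupling from $H$ to $G(\Ga)$, then $H$ is commensurable to $G(\Ga)$.
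\end{cor}

\begin{remark}
We do not answer Question~\ref{question} in general. Condition (2) of Theorem~\ref{main} is not necessary for rigidity, as $F_2\times\Z$ shows. However, the theorem becomes false if (2) is allowed to fail at a single vertex (Proposition~\ref{wheel}).
\end{remark}

\subsection{Sketch of proof and organization of the paper}
Let $H$ be quasi-isometric to $G=G(\Ga)$, and assume at first that $\out(G)$ is finite. Then $H$ acts on the right-angled building of $G$ \cite{H17,HK}. To conjugate a finite index subgroup of $H$ into $G$, one needs an invariant labelling of the walls by vertices of $\Ga$, and one needs wall stabilizers to act on panels by translations. In \cite{H18}, star-rigidity makes the standard labelling virtually invariant. We construct a new labelling instead.

\textit{Step 1:} The stabilizer of a wall contains an infinite group of rotations. Let $N\lhd H$ be generated by suitable finite index subgroups of these groups. A ping-pong argument, adapted from Genevois' work on rotative stabilisers \cite{Gen}, gives a convex fundamental domain for $N$. So $H/N$ acts geometrically on a locally finite $CAT(0)$ cube complex, and this complex is hyperbolic when $\Ga$ has no induced 4-cycle. Making a cubical action proper by a filling is the strategy of Groves and Manning \cite{GM}, where the original group is hyperbolic. A different hyperbolic quotient of the building is used in \cite[Section 6]{H18}.

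\textit{Step 2:} We fill twice. After the first filling, Agol's theorem provides a finite index subgroup whose wall stabilizers are direct products. This lets us choose the second filling so that the quotient is the building of a graph product of finite groups. Shepherd's theorem then gives a labelling, which we lift. Steps 1 and 2 occupy Section~\ref{sec filling}, and they replace the combination theorem of \cite{H18}.

\textit{Step 3:} In the presence of partial conjugations, $H$ need not act on the building. In Section~\ref{sec model} we use a larger space, built from the components of complements of stars in the extension graph. We then collect these components into blocks to recover a building. The sizes of the blocks are modelled on Huang's prime RAAG's \cite{H25}.

Section~\ref{sec sector} sets up a language which covers all of these spaces. Theorem~\ref{lattice} is proved in Section~\ref{sec lattice}, and Section~\ref{sec failure} gives the counterexample mentioned above.

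\section{Preliminaries}

\subsection{RAAG's as graph products}
We identify a set of vertices with the subgraph it induces. The \textit{graph product} of groups $\{G_a\}_{a\in\La}$ over a finite graph $\La$ is the quotient of their free product in which $G_a$ and $G_b$ commute for adjacent $a,b$. For $\Delta\subset\La$, let $G_\Delta$ be the subgroup generated by the $G_a$ with $a\in\Delta$.

\begin{lem}\label{graph}
Let $\Ga$ be as in Theorem~\ref{main}. Let $\La\subset\Ga$ contain one vertex from each class $[v]$, and put $n(a)=|[a]|$. Then $G(\Ga)$ is the graph product over $\La$ of the groups $\Z^{n(a)}$. For each $a\in\La$ the following hold in $\La$.
\begin{enumerate}
\item $\La\setminus St(a)\neq\emptyset$, and no proper subset of $lk(a)$ separates $\La$.
\item Each vertex of $lk(a)$ has a neighbour in each component of $\La\setminus St(a)$.
\item $lk(a)\not\subset St(b)$ for all $b\ne a$.
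\end{enumerate}
\end{lem}

\begin{proof}
The classes $[v]$ are cliques, and two of them are joined by all possible edges or by none. This gives the first assertion and (1). For $b\in lk(a)$, the complement of $lk(a)\setminus\{b\}$ is connected, which gives (2). If $b$ is adjacent to $a$, then (3) follows from (1) and (2) applied to $b$. If not, and $lk(a)\subset St(b)$, then $lk(a)$ is a clique because there is no induced 4-cycle. It contains some vertex $c$ since $\La$ is connected. Then $lk(a)\subset St(c)$, contradicting the adjacent case.
\end{proof}

\subsection{Four known theorems}
A \textit{maximal standard flat} in $G(\Ga)$ is a left coset of the subgroup generated by a maximal clique.

\begin{thm}[Huang {\cite[Sections 1 and 2]{H25}}]\label{flats}
Suppose there are no distinct non-adjacent vertices $u,v\in\Ga$ with $lk(u)\subset lk(v)$. Then an $(L,A)$-quasi-isometry of $G(\Ga)$ sends each maximal standard flat to within Hausdorff distance $C$ of a maximal standard flat, where $C=C(L,A,\Ga)$.
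\end{thm}

The uniformity of $C$ is the assertion that maximal cliques are stable in the sense of \cite{H17}.

\begin{thm}[Agol \cite{Agol}, Haglund--Wise \cite{HW}]\label{agol}
A hyperbolic group acting properly and cocompactly on a $CAT(0)$ cube complex is virtually torsion free, and its quasiconvex subgroups are separable.
\end{thm}

The \textit{building} of a graph product $G$ is the $CAT(0)$ cube complex whose vertices are the cosets $gG_\Delta$, with $\Delta$ a possibly empty clique. Its edges join $gG_\Delta$ to $gG_{\Delta\sqcup\{a\}}$.

\begin{thm}[Shepherd {\cite[Corollary 1.9]{Sh}}]\label{shepherd}
Let $\bar G$ be a graph product of non-trivial finite groups over a finite graph with no induced 4-cycle, and let $Y$ be its building. For every uniform lattice $\bar H$ in the full cubical automorphism group $\aut(Y)$, there is $\phi\in\aut(Y)$ such that $\phi\bar H\phi^{-1}\cap\bar G$ has finite index in both groups.
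\end{thm}

\begin{thm}[Trofimov \cite{Tro}]\label{trofimov}
Let $L$ act vertex-transitively on a connected locally finite graph of polynomial growth. Then the vertices have an $L$-invariant partition into finite sets, such that the permutation group induced on the parts has finite stabilizers.
\end{thm}

\section{The structure of sector spaces}\label{sec sector}
The spaces of this section are quasi-median graphs written in coordinates; compare the quasi-cubulation in \cite{Gen}. We include the short proofs of the properties we need.

\subsection{Walls and chambers}
Let $\P$ be a countable simplicial graph. Its vertices are called \textit{walls}. Two walls are \textit{disjoint} if they are distinct and not adjacent.

\begin{definition}
A \textit{sector system} on $\P$ consists of a countably infinite set $S_w$ and a map $\rho_w:\P\setminus St(w)\to S_w$ for each wall $w$, such that
\begin{equation}\label{axiom}
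\rho_w(u)\ne\rho_w(v)\ \Longrightarrow\ u,v\text{ are disjoint and }\rho_u(v)=\rho_u(w).
\end{equation}
A tuple $x\in\prod_wS_w$ is \textit{consistent} if $x_v=\rho_v(w)$ or $x_w=\rho_w(v)$ whenever $v,w$ are disjoint. The wall $w$ is \textit{at} $x$ if $x_v=\rho_v(w)$ for every $v$ disjoint from $w$. Let $\P_x$ be the set of walls at $x$.

A \textit{sector space} $Q$ is the set of all consistent tuples which differ from a given one in finitely many coordinates, provided that $\P_x$ is finite for all $x\in Q$ and each finite clique of $\P$ lies in $\P_x$ for some $x\in Q$. The elements of $Q$ are called \textit{chambers}. An \textit{automorphism} of $Q$ is an automorphism $g$ of $\P$, together with bijections $S_w\to S_{gw}$ which respect the maps $\rho_w$ and preserve $Q$.
\end{definition}

If $w\in\P_x$, then any change of the coordinate $x_w$ gives another chamber. We call this \textit{crossing} $w$. The walls in $\P_x\cap St(w)$ are still at the new chamber. A \textit{gallery} is a sequence of crossings.

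More generally, for a clique $\Delta\subset\P_x$, all tuples which agree with $x$ outside $\Delta$ are chambers. They form a \textit{prism} with clique $\Delta$, which is called a \textit{panel of $w$} if $\Delta=\{w\}$. The set $Q_w=\{x\in Q\mid w\in\P_x\}$ is a product $S_w\times S_w^\perp$, where $S_w^\perp\subset\prod_{v\in lk(w)}S_v$.

Write $v<_xw$ if $v,w$ are disjoint and $x_v\ne\rho_v(w)$. One should think of $v$ as separating $x$ from $w$.

\begin{lem}\label{order}
Let $x,y\in Q$.
\begin{enumerate}
\item The relation $<_x$ is a strict partial order in which each wall has finitely many predecessors. Its set of minimal elements is $\P_x$.
\item Some gallery from $x$ to $y$ crosses each wall $w$ with $x_w\neq y_w$ once, and crosses no other wall.
\item If $v<_xw$, then each wall in $\P_x\cap St(w)$ is adjacent to $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $u<_xv<_xw$. Consistency gives $\rho_v(u)=x_v\ne\rho_v(w)$. By (\ref{axiom}), $u,w$ are disjoint and $\rho_u(w)=\rho_u(v)\ne x_u$, so $u<_xw$. A chamber of $Q_w$ differs from $x$ at every predecessor of $w$. This proves (1).

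Suppose $x_w\ne y_w$ and $v<_xw$. Then $y_w\neq x_w=\rho_w(v)$, so $y_v=\rho_v(w)\ne x_v$. Hence if $x\neq y$, they differ at some wall of $\P_x$, and (2) follows by induction.

In (3), let $u\in\P_x\cap St(w)$. Then $u\neq v$. If $u,v$ were disjoint, we would have $\rho_v(u)=x_v\ne\rho_v(w)$, contrary to (\ref{axiom}).
\end{proof}

By (2), any two chambers of $Q_w$ are joined by a gallery in $Q_w$ which crosses only walls of $St(w)$. If $x\notin Q_w$, a \textit{step towards $w$} consists in choosing a minimal $v<_xw$ and changing $x_v$ to $\rho_v(w)$. This removes exactly $v$ from the predecessors of $w$, so finitely many steps lead to $Q_w$.

Encode a prism with clique $\Delta$ by the tuple which has a new symbol $*$ on $\Delta$, and the constant coordinates of the prism elsewhere. In this way prisms correspond to the consistent tuples in $\prod_w(S_w\cup\{*\})$ which differ from a chamber in finitely many places. Regard $S_w\cup\{*\}$ as a tree with centre $*$ and leaves $S_w$. Consistency is preserved by coordinatewise medians, because two of any three tuples satisfy the same alternative for a given pair $v,w$. So the prisms span a connected median-closed subgraph of a restricted product of trees. Such a subgraph is isometrically embedded and median. It is therefore the 1-skeleton of a $CAT(0)$ cube complex \cite{Che}, which we denote by $|Q|$. Restricting each coordinate to a subtree defines a convex subcomplex.

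\subsection{Labellings}
A \textit{labelling} of $Q$ by a finite graph $\La$ is a map $\ell:\P\to\La$ which restricts to a graph isomorphism $\P_x\to\La$ for every chamber $x$.

\begin{example}\label{standard}
Let $G$ be a graph product over $\La$ of infinite finitely generated groups. Its Cayley graph with respect to $\bigcup_aG_a\setminus\{1\}$ is quasi-median; see \cite[Sections 2 and 8]{Gen} for this and the facts below. Let $\P$ be the crossing graph of its hyperplanes. Let $S_w$ be the set of sectors of $w$, and let $\rho_w(v)$ be the sector containing the carrier of $v$. Recording the sectors which contain an element identifies $G$ with a sector space. The prisms are the cosets $gG_\Delta$ with $\Delta$ a clique. If $gG_a$ is a panel of $w$, then $Q_w=gG_{St(a)}$, and $\ell(w)=a$ defines a labelling. When every $G_a$ is $\Z$, the graph $\P$ is the extension graph of \cite{KK}.

Fix finite generating sets of the $G_a$. Each $S_w$ inherits a metric $d_w$ from any panel of $w$, and the word metric of $G$ is
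\begin{equation}\label{distance}
d(x,y)=\sum_wd_w(x_w,y_w).
\end{equation}
In particular $d(x,Q_w)=\sum_{v<_xw}d_v(x_v,\rho_v(w))$.
\end{example}

The next lemma is a converse to this example. It plays the role of the atlases in \cite{Hag,Sh}.

\begin{lem}\label{develop}
Let $\ell:\P\to\La$ be a labelling of $Q$, and let $G$ be the graph product of groups $\{G_a\}_{a\in\La}$. For each $w$, let $T_w\subset S_w$ be a subset with a simply transitive right action of $G_{\ell(w)}$. Assume that $D=Q\cap\prod_wT_w$ is non-empty. Then $G$ acts simply transitively on $D$ from the right, where $g\in G_a$ moves $x$ by acting on $x_w$ for the wall $w\in\P_x$ labelled $a$.
\end{lem}

\begin{proof}
Crossing $w$ keeps $\P_x\cap St(w)$ at the chamber, so the defining relations of $G$ hold. Transitivity follows from Lemma~\ref{order}(2).

Write $g\ne1$ as a product $g_1\cdots g_k$ of elements of vertex groups with $k$ minimal. The gallery $x^i=xg_1\cdots g_i$ crosses walls $w_1,\dots,w_k$. Suppose $w_i=w_j$ with $j-i>0$ minimal. Then $x^i$ and $x^{j-1}$ lie in $Q_{w_i}$ and differ at each of $w_{i+1},\dots,w_{j-1}$, so these walls are adjacent to $w_i$. Hence $g_j$ can be moved next to $g_i$, contradicting the choice of $k$. So the $w_i$ are distinct and $xg\ne x$.
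\end{proof}

\begin{lem}\label{no square}
If $Q$ has a labelling by a graph with no induced 4-cycle, then $\P$ has no induced 4-cycle.
\end{lem}

\begin{proof}
Suppose $u,v_1,w,v_2$ is an induced 4-cycle. Keeping the other three walls fixed, choose $u$ and $x\in Q_u$ so that $w$ has as few $<_x$-predecessors as possible. If $x\notin Q_w$, take a step towards $w$, crossing a wall $t$. If $t\in St(u)$, then $u$ is at the new chamber. Otherwise $\rho_t(u)=x_t\ne\rho_t(w)$, so (\ref{axiom}) forces $t$ to be adjacent to $v_1$ and $v_2$, and $t$ can replace $u$. Both cases contradict minimality.

Thus $u,w\in\P_x$, and their labels are distinct and non-adjacent. Now treat the pair $v_1,v_2$ in the same way. The four labels then form an induced 4-cycle, a contradiction.
\end{proof}

\subsection{Rotations}
A \textit{rotation about $w$} is an automorphism which fixes $w$ and acts trivially on $S_w^\perp$. Equivalently, it fixes every wall of $St(w)$ and acts trivially on $S_v$ for all $v\in lk(w)$. Indeed, let $g$ be a rotation and $v\in lk(w)$. Take $x,y\in Q_v\cap Q_w$ which differ only at $v$, with $x_v$ arbitrary. Then $gx$ and $gy$ differ only at $gv$, while $(gx)_v=x_v\neq y_v=(gy)_v$. Hence $gv=v$ and $g$ fixes $x_v$. The converse is clear.

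\begin{lem}\label{homogeneous}
Let $\A$ be a group of automorphisms of $Q$. Suppose that for each $w$, the rotations about $w$ in $\A$ act transitively on $S_w$. Then for any $o\in Q$ there is a labelling $\ell:\P\to\P_o$ with $\ell(w)\in\A w$ for all $w$.
\end{lem}

\begin{proof}
By Lemma~\ref{order}(1), the walls can be listed as $w_1,w_2,\dots$ so that $w_j<_ow_k$ implies $j<k$. Let $Y_k$ be the set of chambers which agree with $o$ outside $\{w_1,\dots,w_k\}$. If $x\in Y_k\setminus Y_{k-1}$, then $w_k$ is at $x$. For if $v<_xw_k$, then $\rho_{w_k}(v)=x_{w_k}\ne o_{w_k}$. So $w_k<_ov$ and $x_v=o_v=\rho_v(w_k)$, a contradiction.

For each $s\in S_{w_k}$, choose a rotation $r_s\in\A$ about $w_k$ which sends $s$ to $o_{w_k}$, taking $r_s=1$ if $s=o_{w_k}$. Define isomorphisms $\ell_x:\P_x\to\P_o$ inductively. Let $\ell_o$ be the identity, and for $x\in Y_k$ put $\ell_x=\ell_{r_sx}\circ r_s$, where $s=x_{w_k}$. Note that $r_sx\in Y_{k-1}$.

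We claim that if $x,y\in Y_k$ are related by crossing $v$, then $\ell_x=\ell_y$ on $\P_x\cap St(v)$. If $v=w_k$, the two rotations involved fix $St(v)$ and send $x$ and $y$ to the same chamber. If $v\neq w_k$, the two rotations coincide, and the claim follows by induction on $k$. Since $Q_w$ is connected by crossings of walls in $St(w)$, the value $\ell(w)=\ell_x(w)$ does not depend on $x\in Q_w$.
\end{proof}

\section{Construction of the finite index subgroup}\label{sec filling}

\subsection{Stabilizers of walls}
An action of a group $H$ on a sector space $Q$ is \textit{geometric} if there are finitely many orbits of chambers and their stabilizers are finite. In that case there are finitely many orbits of walls, the cliques of $\P$ have bounded size, and the stabilizer $H_w$ of a wall has finitely many orbits in $Q_w$. Let $R_w\lhd H_w$ be the subgroup of rotations, and let $K_w\lhd H_w$ be the kernel of the action on $S_w$. A rotation which fixes a point of $S_w$ fixes a chamber, so $R_w$ acts on $S_w$ with finite stabilizers.

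\begin{definition}
A geometric action is \textit{reducible} if, for every $w$, the subgroup $R_wK_w$ has finite index in $H_w$, and $R_w$ is finitely generated and virtually free or virtually free abelian. It is \textit{split} if in addition $H$ acts freely on $Q$, $H_w=R_w\times K_w$, and $R_w$ is free or free abelian.
\end{definition}

For a reducible action, $R_w$ has finitely many orbits in $S_w$. We will verify reducibility with the next lemma. The first paragraph of its proof is an argument of Kleiner \cite[Lemma 4.11]{H18}.

\begin{lem}\label{reducible}
Let $L$ act on connected locally finite graphs $Z_1,Z_2$, with kernels $L_1,L_2$. Suppose the action on pairs of vertices in $Z_1\times Z_2$ has finite stabilizers and finitely many orbits. If $Z_1$ has polynomial growth, then $L_1L_2$ has finite index in $L$.
\end{lem}

\begin{proof}
Fix vertices $z_i\in Z_i$. We first show that if a normal subgroup $M\lhd L$ acts properly and cocompactly on $Z_i$, then $L_i$ has finite index in the stabilizer $L_{z_i}$. The group $M$ is finitely generated. Conjugation by $L_{z_i}$ does not change how far an element of $M$ moves $z_i$, so each generator has finitely many $L_{z_i}$-conjugates. Hence a finite index subgroup of $L_{z_i}$ centralizes $M$ and fixes pointwise a finite set meeting every $M$-orbit. This subgroup acts trivially on $Z_i$.

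The group $L_{z_1}$ acts properly and cocompactly on $Z_2$, and $L_{z_2}$ does so on $Z_1$. Apply Theorem~\ref{trofimov} to the orbit $Lz_1$, made into a connected graph by joining points within a suitable distance. The kernel of the action on the parts is normal in $L$, and it meets $L_{z_1}$ in a finite index subgroup of both. By the first paragraph, $L_2$ has finite index in $L_{z_2}$. Now take $M=L_2$ to see that $L_1$ has finite index in $L_{z_1}$. So $L_1L_2$ has finitely many orbits in $Z_1\times Z_2$, and the lemma follows.
\end{proof}

\subsection{The quotient by rotations}
Let $H$ act geometrically on $Q$. A \textit{filling} is a family of subgroups $N_w\le R_w$ such that $hN_wh^{-1}=N_{hw}$ for all $h\in H$, and $N_w$ acts freely on $S_w$ with a finite number of orbits, at least two. Let $N\lhd H$ be the subgroup generated by all the $N_w$.

If $v,w$ are adjacent, then $N_w$ normalizes $N_v$ and acts trivially on $S_v$, on which $N_v$ acts faithfully. So $N_v$ and $N_w$ commute.

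Fix $o\in Q$. Choose sets $T_w\subset S_w$ of representatives for the $N_w$-orbits with $o_w\in T_w$, and put $D=Q\cap\prod_wT_w$. Let $\W=\bigcup_{x\in D}\P_x$.

\begin{prop}\label{domain}
The group $N$ acts freely on $Q$, and each orbit meets $D$ exactly once. Let $r:Q\to D$ be the resulting retraction. For $w\in\W$ we have $r(Q_w)=D\cap Q_w$ and $N\cap H_w\le N_wK_w$.
\end{prop}

\begin{proof}
Let $N_0$ be generated by the $N_w$ with $w\in\W$. If a panel of $w$ meets $D$, then it lies in $N_wD$. So $N_0D$ is closed under crossings and equals $Q$. Hence $N_0\W=\P$ and $N_0=N$.

Write $n\in N\setminus\{1\}$ as $n_1\cdots n_k$, with $n_i\in N_{w_i}$, $w_i\in\W$ and $k$ minimal. Put $w=w_1$. We show by induction on $k$ that $(nx)_w\notin T_w$ for all $x\in D$. Let $j>1$ be the least index for which $w_j$ is not adjacent to $w$, and put $y=n_j\cdots n_kx$. If there is no such index, put $y=x$.

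We claim that $y_w\in T_w$. This is clear if $y=x$. Otherwise $w_j\ne w$ by the minimality of $k$, so $w_j$ and $w$ are disjoint. Since both walls lie in $\W$, we have $\rho_{w_j}(w)\in T_{w_j}$ and $\rho_w(w_j)\in T_w$. By induction $y_{w_j}\notin T_{w_j}$. Consistency now gives $y_w=\rho_w(w_j)\in T_w$.

The elements $n_i$ between $n_1$ and $y$ are rotations about neighbours of $w$, so they do not change the $w$-coordinate. Therefore $(nx)_w=n_1y_w\notin T_w$. This proves that $nD\cap D=\emptyset$.

For $w\in\W$, let $M$ be generated by the $N_v$ with $v\in St(w)$. Then $M\le N_wK_w$. The argument of the first paragraph, applied to galleries in $Q_w$, gives $M(D\cap Q_w)=Q_w$. So $r(Q_w)=D\cap Q_w$. If $n\in N\cap H_w$ and $x\in D\cap Q_w$, then $nx\in mD$ for some $m\in M$, and hence $n=m$.
\end{proof}

The prisms which meet $D$ span a locally finite convex subcomplex $|D|\subset|Q|$. Let $F$ be such a prism, with clique $\Delta$. The group $\prod_{w\in\Delta}N_w$ moves each chamber of $F$ into $F\cap D$, so $r(F)=F\cap D$. Since $|T_w|\geq2$, these intersections determine the prisms and the inclusions between them. Every prism of $Q$ has an $N$-translate which meets $D$. Thus the vertices of $|D|$ are identified with the $r$-images of all prisms, ordered by inclusion. It follows that the action of $\bar H=H/N$ on $D=N\backslash Q$ extends to a proper and cocompact action on $|D|$.

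\begin{lem}\label{hyperbolic}
If $\P$ has no induced 4-cycle, then $|D|$ is hyperbolic.
\end{lem}

\begin{proof}
Otherwise $|D|$ contains a copy of the square tiling of the plane which is isometrically embedded for the $l^1$-metric \cite[Lemma 6.2]{H18}. Each edge changes the coordinate of one wall, and opposite edges of a square have the same wall. The two walls of a square are distinct, and at one corner both have the entry $*$. By consistency they are adjacent. So each horizontal wall is adjacent to each vertical wall.

A geodesic changes any coordinate at most twice, so there are infinitely many walls of each kind. As cliques have bounded size, two of the horizontal walls are disjoint, and so are two of the vertical ones. These four walls form an induced 4-cycle.
\end{proof}

\subsection{The first filling}

\begin{prop}\label{split}
Suppose $\P$ has no induced 4-cycle and $H$ acts reducibly on $Q$. Then the action of some finite index subgroup of $H$ is split.
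\end{prop}

\begin{proof}
For one wall $w$ in each orbit, choose a characteristic finite index subgroup $N_w\le R_w$ which is properly contained in a free or free abelian subgroup of $R_w$. These subgroups and their conjugates form a filling. By Lemma~\ref{hyperbolic}, Theorem~\ref{agol} applies to $\bar H$.

Let $w\in\W$ and $L_w=N_wK_w$. The image of $L_w$ in $\bar H$ acts on $r(Q_w)=D\cap Q_w$ with finitely many orbits. So it acts cocompactly on the convex subcomplex of $|D|$ spanned by the prisms contained in $Q_w$. It is therefore quasiconvex, and hence separable. Thus $L_wN$ is separable in $H$. By Proposition~\ref{domain},
\[
L_wN\cap H_w=L_w(N\cap H_w)=L_w.
\]
Since $L_w$ has finitely many cosets in $H_w$, there is a finite index subgroup $H^w\le H$ which contains $N$ and satisfies $H^w\cap H_w=L_w$.

Let $w$ run over finitely many walls of $\W$ representing all orbits. Intersect the normal cores of the $H^w$ with the preimage of a torsion free finite index subgroup of $\bar H$, and call the result $H'$. Chamber stabilizers are finite and inject into $\bar H$, so $H'$ acts freely on $Q$. For every wall $w$ we have $N_w\le H'_w\le N_wK_w$, whence $H'_w=N_w\times(K_w\cap H')$. A rotation in $K_w\cap H'$ fixes a chamber and so is trivial. Hence $N_w$ is the full group of rotations about $w$ in $H'$.
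\end{proof}

\subsection{The second filling}

\begin{thm}\label{labelling}
Let $\ell:\P\to\La$ be a labelling of $Q$, where $\La$ has no induced 4-cycle. Let $n:\La\to\mathbb N$ be any function. Suppose $H$ acts reducibly on $Q$ and preserves $n\circ\ell$. Then $H$ has a finite index subgroup $H'$ with the following properties.
\begin{enumerate}
\item $H'$ acts freely on $Q$.
\item For each $w$, the permutation group induced by $H'_w$ on $S_w$ acts freely with finitely many orbits. It is isomorphic to a free or free abelian subgroup of finite index in $R_w$.
\item There is an $H'$-invariant labelling $\ell':\P\to\La$ with $n\circ\ell'=n\circ\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{no square} and Proposition~\ref{split}, we may assume that the action is split. Then (1) and (2) hold for every finite index subgroup, and it remains to arrange (3).

Choose distinct integers $q_i>|\La|$, one for each value $i$ of $n$, all divisible by each of the finitely many numbers $|R_w\backslash S_w|$. The group $R_w$ surjects onto $\Z$, so it has a normal subgroup $N_w$ with exactly $q_{n(\ell(w))}$ orbits in $S_w$. This subgroup is normal in $H_w=R_w\times K_w$. Making one choice in each orbit of walls, we obtain a filling.

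Let $\bar G$ be the graph product over $\La$ of the cyclic groups $\bar G_a=\Z/q_{n(a)}$. Lemma~\ref{develop} identifies $D$ with $\bar G$, and $|D|$ with the building of $\bar G$. Since $H$ acts freely on $Q$, the group $\bar H$ acts freely on $D$. So it is a uniform lattice in $\aut(|D|)$. Let $\phi$ be given by Theorem~\ref{shepherd}, and let $H'\le H$ be the preimage of $\bar H\cap\phi^{-1}\bar G\phi$.

The chambers have valence $|\La|$ in $|D|$, and all other vertices have valence at least $\min q_i>|\La|$. So $\phi$ preserves the set of chambers. The size of the clique of a prism is its distance from this set. Hence $\phi$ preserves these sizes and the inclusions between prisms.

If $E$ is a panel of $Q$, then $\phi(r(E))$ is a coset of a unique vertex group $\bar G_a$. Put $\ell'(E)=a$. Suppose two panels of the same wall lie in a prism whose clique is an edge. Their images are equal or disjoint, and lie in one coset of some $\bar G_a\times\bar G_b$. So they receive the same label. By Lemma~\ref{order}(2), $\ell'(E)$ depends only on the wall $w$ of $E$, and we denote it by $\ell'(w)$.

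For each chamber $x$, the map $\phi\circ r$ is an isomorphism from the poset of prisms containing $x$ to the corresponding poset at $\phi(r(x))$. So $\ell'$ is a labelling. It is $H'$-invariant, because left multiplication in $\bar G$ sends cosets of $\bar G_a$ to cosets of $\bar G_a$. Finally, counting the chambers of $r(E)$ gives $q_{n(\ell'(w))}=q_{n(\ell(w))}$, so $n\circ\ell'=n\circ\ell$.
\end{proof}

\begin{cor}\label{abelian}
In Theorem~\ref{labelling}, suppose each $R_w$ is virtually $\Z^{n(\ell(w))}$. Then $H$ is commensurable to the graph product over $\La$ of the groups $\Z^{n(a)}$.
\end{cor}

\begin{proof}
Let $w$ be a wall and $m=n(\ell'(w))$. The group induced by $H'_w$ on $S_w$ is a copy of $\Z^m$ acting freely, say with $k$ orbits. Embed it in $\Z^m$ with index $k$, and identify $S_w$ equivariantly with $\Z^m$. This gives a simply transitive action of $\Z^m$ on $S_w$ which commutes with $H'_w$. Do this for one wall in each $H'$-orbit, and transport the actions by $H'$.

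Apply Lemma~\ref{develop} with the labelling $\ell'$ and $T_w=S_w$. We obtain a simply transitive right action of the graph product on $Q$ which commutes with $H'$. As $H'$ acts freely with finitely many orbits, it embeds in the graph product with finite index.
\end{proof}

\section{A model for groups quasi-isometric to RAAG's}\label{sec model}
In this section $\Ga$ is as in Theorem~\ref{main}. We view $G=G(\Ga)$ as the graph product of Lemma~\ref{graph}, and let $Q=G$ be the sector space of Example~\ref{standard}. The \textit{rank} of a wall $w$ is $n(w)=n(\ell(w))$, so that $S_w$ is isometric to $\Z^{n(w)}$. By Lemma~\ref{no square}, $\P$ has no induced 4-cycle.

\subsection{The space of branches}
A \textit{branch} of $w$ is a connected component of $\P\setminus St(w)$; compare \cite{H25}. Let $\hat S_w$ be the set of branches of $w$, and let $\hat\rho_w(v)$ be the branch containing $v$. By (\ref{axiom}), $\rho_w$ is constant on each branch. So it induces a map $p:\hat S_w\to S_w$.

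\begin{lem}\label{branches}
Let $w$ be a wall and $x\in Q$.
\begin{enumerate}
\item If $w\notin\P_x$, then $\ell(\P_x\cap St(w))$ is a proper subset of $lk(\ell(w))$. In particular $\P_x\setminus St(w)$ lies in a single branch.
\item If $w\in\P_x$, then every branch in $p^{-1}(x_w)$ meets $\P_x$. Hence $p:\hat S_w\to S_w$ is onto and at most $|\La|$-to-one.
\item Each wall of $lk(w)$ has a neighbour in each branch of $w$.
\item The sets $\hat S_w$ and the maps $\hat\rho_w$ form a sector system.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take steps from $x$ towards $w$, and let $v$ be the last wall crossed. Then $v<_xw$, and $\ell(v)\ne\ell(w)$ because $v$ and $w$ are at a common chamber. By Lemma~\ref{order}(3), the labels of $\P_x\cap St(w)$ lie in $lk(\ell(v))\cap lk(\ell(w))$. Now apply parts (3) and (1) of Lemma~\ref{graph}.

(2) Let $B\in p^{-1}(x_w)$, and pick $y$ such that $B$ meets $\P_y$. If $y\notin Q_w$, then by (1) the wall crossed in a step towards $w$ lies in $B$, and it is at the next chamber. So we may assume $y\in Q_w$. Then $y_w=p(B)=x_w$, so some gallery in $Q_w$ from $y$ to $x$ crosses only walls of $lk(w)$. Let $v$ be the first of them. The branch $B$ contains a component of $\P_y\setminus St(w)$. By Lemma~\ref{graph}(2) this component contains a neighbour of $v$, which is at the next chamber. Continuing, we find that $B$ meets $\P_x$. Surjectivity follows from $\P_x\not\subset St(w)$.

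(3) Given $v\in lk(w)$ and a branch $B$, choose $x\in Q_v\cap Q_w$ with $x_w=p(B)$. Then use (2) and Lemma~\ref{graph}(2).

(4) Let $u,v$ lie in different branches of $w$, and let $B$ be the branch containing $v$. Then $B\cap St(u)=\emptyset$. Pick $x\in Q_w$. There is a wall $t\in\P_x\cap lk(w)$ outside $St(u)$. This follows from Lemma~\ref{graph}(3), directly if $u\in\P_x$, and by applying (1) to $u$ otherwise. By (3), the set $B\cup\{t,w\}$ is connected, and it avoids $St(u)$. Thus $\hat\rho_u(v)=\hat\rho_u(w)$.
\end{proof}

Applying $p$ coordinatewise sends consistent tuples to consistent tuples. Let $\hat Q$ be the set of consistent tuples $\xi\in\prod_w\hat S_w$ with $p(\xi)\in Q$.

\begin{lem}\label{hatQ}
The set $\hat Q$ is a sector space on which $\aut(\P)$ acts. The map $p:\hat Q\to Q$ is onto and has finite fibres. If $p(\xi)=x$, then each branch $\xi_w$ meets $\P_x$, and it contains $\P_x\setminus St(w)$ when $w\notin\P_x$.
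\end{lem}

\begin{proof}
We start with the last statement. For $w\in\P_x$ it is Lemma~\ref{branches}(2). Otherwise, let $v<_xw$ be minimal. Then $w\notin\xi_v$, so $v\in\xi_w$ by consistency, and Lemma~\ref{branches}(1) applies. In particular $x$ determines $\xi$ outside $\P_x$, so the fibres are finite.

Suppose $x,y$ are related by crossing $v$, and $w\notin\P_x\cup\P_y$. The set $\P_x\cap St(v)$ lies in $\P_y$. It does not lie in $St(w)$, by Lemma~\ref{branches}(1) and Lemma~\ref{graph}(3). So tuples over $x$ and $y$ agree at $w$.

Next let $\Delta$ be a maximal clique of $\P$. Choose $\xi_w$ arbitrarily for $w\in\Delta$. For $w\notin\Delta$, let $\xi_w$ be the branch containing $\Delta\setminus St(w)$. We check consistency for disjoint walls $v,w$. It is clear if one of them is in $\Delta$. If neither is and $v\notin\xi_w$, pick $u\in\Delta\cap\xi_w$. By (\ref{axiom}), $u$ and $w$ lie in the same branch of $v$, so $w\in\xi_v$.

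Every wall of $\Delta$ is at these tuples, and $p$ maps them onto the prism with clique $\Delta$. The labelling shows that a maximal clique of $\P_x$ is maximal in $\P$. Hence these prisms cover $Q$, and $p$ is onto. By the first two paragraphs, $\hat Q$ is then exactly one class of consistent tuples modulo finite changes. A wall at $\xi$ is also at $p(\xi)$, so $\hat Q$ is a sector space. It is invariant under $\aut(\P)$ because the family of tuples built from maximal cliques is.
\end{proof}

\subsection{The action of quasi-isometries}

\begin{lem}\label{qi}
Every $(L,A)$-quasi-isometry $f$ of $G$ induces a rank-preserving automorphism $f_*$ of $\P$. The assignment $f\mapsto f_*$ respects composition and is unaffected by bounded perturbations. Moreover, $d(p(f_*\xi),f(p(\xi)))$ is bounded in terms of $L,A,\Ga$ for all $\xi\in\hat Q$.
\end{lem}

\begin{proof}
Below, ``uniformly'' refers to constants which depend only on $L,A,\Ga$. Let $f^{-1}$ denote a quasi-inverse.

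Suppose prisms $F_1,\dots,F_m$ with cliques $\Delta_i$ all meet a ball of radius $C$. Let $F\subset F_1$ be a prism with clique $\bigcap\Delta_i$ which meets this ball. By (\ref{distance}), $F$ lies within $2C$ of each $F_i$, and any point within $C$ of all the $F_i$ lies within $3mC$ of $F$.

By Lemma~\ref{graph}(3), a panel $E$ is the intersection of the maximal prisms containing it, and Theorem~\ref{flats} applies to these prisms. Using the last estimate in both the source and the target, we see that $f(E)$ is uniformly Hausdorff close to a prism $F$. As $F$ is unbounded, it contains a panel $E'$. In the same way, $f^{-1}(E')$ is close to an unbounded prism, which lies in a neighbourhood of $E$. By (\ref{distance}), this prism is a panel with the same wall as $E$. So $E'$ and $F$ are at finite Hausdorff distance, and $F=E'$.

Again by (\ref{distance}), two panels have the same wall exactly when their Hausdorff distance is finite. So $f$ induces a rank-preserving permutation $f_*$ of the walls, and $f(Q_w)$ is within a uniform Hausdorff distance $C_1$ of $Q_{f_*w}$. We have $v\in St(w)$ exactly when a panel of $v$ lies in a neighbourhood of $Q_w$. Thus $f_*\in\aut(\P)$. The statements about composition and perturbation are clear.

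Write $v'=f_*v$, $x=p(\xi)$ and $y=p(f_*\xi)$. Let $w\in\P_x$, and suppose $v'<_yw'$. Then $w\notin\xi_v$. By Lemma~\ref{hatQ}, $v\in\P_x$ and $\xi_v$ contains a wall $t\in\P_x$. So $y_{v'}=\rho_{v'}(t')$. Both $Q_{t'}$ and $Q_{w'}$ pass within $C_1$ of $f(x)$, so $d_{v'}(y_{v'},\rho_{v'}(w'))\le2C_1$. Summing over $v$ gives $d(y,Q_{w'})\le2C_1|\La|$.

Hence $z=f^{-1}(y)$ is uniformly close to $Q_w$ for all $w\in\P_x$. Every wall is disjoint from some wall of $\P_x$, so (\ref{distance}) gives $d(z,x)\le\sum_{w\in\P_x}d(z,Q_w)$. Thus $y$ is uniformly close to $f(x)$.
\end{proof}

We give $\hat Q$ and $\hat S_w$ the pseudo-metrics pulled back by $p$. Their balls are finite.

\begin{prop}\label{action}
Let $H$ be a finitely generated group quasi-isometric to $G$. Then a finite index subgroup of $H$ has a split action on $\hat Q$ with $R_w\cong\Z^{n(w)}$ for all $w$. This action is by uniform quasi-isometries of the form $f_*$.
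\end{prop}

\begin{proof}
The group $H$ has a proper and cobounded quasi-action on $G$. By Lemma~\ref{qi}, it induces a geometric action on $\hat Q$ by uniform quasi-isometries.

The pseudo-metric on $\hat Q_w=\hat S_w\times\hat S_w^\perp$ is a sum of pseudo-metrics on the factors, and $H_w$ acts on each factor by uniform quasi-isometries. Join two points of a factor if some $H_w$-translate of the pair is at distance at most 1. The edges have bounded length, so the two graphs are locally finite. The graph on $\hat S_w$ is connected and quasi-isometric to $\Z^{n(w)}$. The graph on $\hat S_w^\perp$ is connected by Lemma~\ref{order}(2).

By Lemma~\ref{reducible}, $R_wK_w$ has finite index in $H_w$. So $R_w$ acts properly and cocompactly on the first graph, and is virtually $\Z^{n(w)}$ by the rigidity of free abelian groups. Now apply Proposition~\ref{split}.
\end{proof}

If $\out(G)$ is finite, then $\hat Q=Q$ by Lemma~\ref{branches}(2). In that case Corollary~\ref{abelian} finishes the proof of Theorem~\ref{main}, and Corollary~\ref{finite out} follows. The rest of this section deals with separating stars.

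\subsection{Matching the branches}
Let $\A_0\le\aut(\P)$ be the group of all $f_*$. By Lemma~\ref{branches}(3), an automorphism of $\P$ acts on $\hat Q$ as a rotation about $w$ exactly when it fixes $St(w)$ pointwise. Call two branches of $w$ \textit{similar} if some rotation about $w$ in $\A_0$ takes one to the other.

The stabilizer of $w$ in $G$ is a conjugate of $G_a\times G_{lk(a)}$, where $a=\ell(w)$. The first factor acts by rotations, simply transitively on $S_w$. The second is generated by rotations about neighbours of $w$, so it acts trivially on $\hat S_w$. Thus the action of $G$ on $\hat Q$ is split. It also follows that $\hat S_w$ has finitely many similarity classes $\C_1,\dots,\C_k$, and that $p:\C_i\to S_w$ is $m_i$-to-one for some $m_i\geq1$. Define the \textit{weight} of $\C_i$ to be $\mu_i=m_i/\gcd(m_1,\dots,m_k)$.

For positive integers $b,c$, there is a bijection
\begin{equation}\label{density}
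\C_i\times\{1,\dots,b\}\to\C_j\times\{1,\dots,c\}
\end{equation}
which moves first coordinates a bounded distance if and only if $bm_i=cm_j$. To see this, match the fibres of $p$ in one direction, and count points over large cubes of $\Z^{n(w)}$ in the other. By Lemma~\ref{qi}, each $g\in\A_0$ induces bijective quasi-isometries $\hat S_w\to\hat S_{gw}$. So $\A_0$ preserves the ratios $m_i/m_j$, and hence the weights.

Let $\A\supset\A_0$ be the group of all automorphisms of $\P$ which preserve rank, similarity and weights. A \textit{grouping} is a choice, for every $w$, of a partition of $\hat S_w$ into \textit{blocks}, each containing exactly $\mu_i$ branches from each class $\C_i$.

\begin{lem}\label{invariant grouping}
A split action as in Proposition~\ref{action} preserves a grouping. The group $G$ preserves a grouping in which every block lies in a fibre of $p$.
\end{lem}

\begin{proof}
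The group $R_w$ acts freely on $\C_i$, say with $e_i$ orbits. So there is an $R_w$-equivariant bijection (\ref{density}) with $b=e_j$ and $c=e_i$. It moves points a bounded distance, since the action is by uniform quasi-isometries with finitely many orbits. Thus the $e_i$ are proportional to the $\mu_i$. As $\gcd(\mu_i)=1$, there is an integer $t$ with $e_i=t\mu_i$ for all $i$.

Divide a set of orbit representatives into $t$ blocks, and translate them by $R_w$. The resulting partition is invariant under $H_w=R_w\times K_w$. Do this for one wall in each orbit and translate. In the case of $G$, take a fibre of $p$ as the set of representatives.
\end{proof}

\begin{lem}\label{conjugate groupings}
For any two groupings $\Pi_1,\Pi_2$ there is $g\in\A$ with $g\Pi_1=\Pi_2$. If they agree at all walls of $St(w)$, then $g$ can be chosen to be a rotation about $w$ which acts trivially on $\hat S_w$.
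\end{lem}

\begin{proof}
Let $v$ be a wall, and let $\sigma$ be a permutation of $\hat S_v$ which preserves each similarity class. For each $B\in\hat S_v$ choose a rotation $g_B\in\A_0$ about $v$ with $g_BB=\sigma B$, taking $g_B=1$ if $\sigma B=B$. Let $r_\sigma$ be the identity on $St(v)$ and $g_B$ on $B$. This is an automorphism of $\P$, since no edge joins different branches. If $u\in B\cup lk(v)$, then every branch of $u$ meets $B\cup St(v)$, by (\ref{axiom}) or by Lemma~\ref{branches}(3). So $r_\sigma$ and $g_B$ induce the same map on $\hat S_u$. Therefore $r_\sigma\in\A$.

Fix $o\in\hat Q$, and list the walls so that $w_j<_ow_k$ implies $j<k$. Put $g_0=1$ and $g_k=r_kg_{k-1}$. Here $r_k=r_\sigma$ for a class-preserving permutation $\sigma$ of $\hat S_{w_k}$ which fixes $o_{w_k}$ and carries the partition given by $g_{k-1}\Pi_1$ to the one given by $\Pi_2$. Such a $\sigma$ exists because both partitions have countably infinitely many blocks, all of the same composition. If the partitions already agree, take $r_k=1$.

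Unless $w_k<_ou$, the element $r_k$ fixes $u$, and it acts trivially on $\hat S_u$ if moreover $u\ne w_k$. So $g_k\Pi_1$ and $\Pi_2$ agree at $w_1,\dots,w_k$. The walls $u$ with $w_k<_ou$ are permuted by $r_k$, and for each of them $o_u$ is the branch containing $w_k$. Hence $r_k$ fixes $o$ and preserves $<_o$.

For each $j$, the sequence $g_k^{-1}w_j$ is constant for $k\ge j$. The sequence $g_ku$ is also eventually constant, as we see by induction on the number of predecessors of $u$. Indeed, by induction the set of predecessors of $g_ku$ is eventually a fixed finite set, and $r_{k+1}$ moves $g_ku$ only if $w_{k+1}$ belongs to it. So the $g_k$ converge pointwise to an automorphism $g$ of $\P$. On each $\hat S_u$ it agrees with $g_k$ for large $k$. Thus $g\in\A$ and $g\Pi_1=\Pi_2$.

For the last statement take $o\in\hat Q_w$. Then no wall outside $St(w)$ precedes a wall of $St(w)$. It follows inductively that $r_k=1$ whenever $w_k\in St(w)$, and that every $g_k$ fixes each $u\in St(w)$ and acts trivially on $\hat S_u$.
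\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H$ be quasi-isometric to $G$, and replace it by the finite index subgroup given by Proposition~\ref{action}. Let $\Pi$ be the $G$-invariant grouping of Lemma~\ref{invariant grouping}, and let $\A_\Pi\le\A$ be its stabilizer. By Lemmas~\ref{invariant grouping} and~\ref{conjugate groupings}, we may conjugate the action of $H$ by an element of $\A$ so that it preserves $\Pi$.

Let $S^\circ_w$ be the set of blocks of $\Pi$ at $w$. Condition (\ref{axiom}) passes to quotients of the sets $\hat S_w$, so we obtain a sector system. Let $Q^\circ$ be the class of consistent tuples which contains the image of $\hat Q$. Then $p$ factors as
\[
\hat Q\to Q^\circ\to Q.
\]
Under either map, a wall at a tuple is also at its image. So $Q^\circ$ is a sector space, on which $\A_\Pi$ acts.

The rotations about $w$ in $\A_\Pi$ are transitive on $S_w^\circ$. Indeed, let $\sigma$ be a class-preserving permutation which exchanges two given blocks and fixes all other branches. The groupings $r_\sigma\Pi$ and $\Pi$ agree on $St(w)$. Lemma~\ref{conjugate groupings} gives a rotation $g$, trivial on $\hat S_w$, with $gr_\sigma\in\A_\Pi$. This element exchanges the two blocks.

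Consequently $\A_\Pi$ is transitive on $Q^\circ$, and the finite-to-one map $\hat Q\to Q^\circ$ is onto. So $G$ and $H$ act geometrically on $Q^\circ$. For either group, passing from $\hat Q$ to $Q^\circ$ can only enlarge $R_w$ and $K_w$. The old and the new rotation group both act on $S^\circ_w$ with finite stabilizers and finitely many orbits. So the new one is virtually $\Z^{n(w)}$, and both actions on $Q^\circ$ are reducible.

By Lemma~\ref{homogeneous}, $Q^\circ$ has a rank-preserving labelling by a finite induced subgraph $\La^\circ\subset\P$. This graph has no induced 4-cycle. By Corollary~\ref{abelian}, both $G$ and $H$ are commensurable to the graph product over $\La^\circ$ of the groups $\Z^{n(w)}$. Hence they are commensurable to each other.
\end{proof}

\section{Uniform lattices in $\aut(X(\Ga))$}\label{sec lattice}

\begin{proof}[Proof of Theorem~\ref{lattice}]
It remains to prove $(1)\Rightarrow(2)$. Call two vertices of $\Ga$ equivalent if they have the same link. Let $\La\subset\Ga$ contain one vertex from each class, and let $n(a)$ be the size of the class of $a$. Then $G=G(\Ga)$ is the graph product over $\La$ of free groups $G_a$ of rank $n(a)$. Let $Q=G$ be the sector space of Example~\ref{standard}. If $\ell(w)=a$, then $S_w$ is the vertex set of a $2n(a)$-regular tree, and $S_w^\perp$ is the vertex set of the Cayley graph of $G_{lk(a)}$.

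Two edges of $X(\Ga)$ at a vertex lie in the same panel exactly when they have the same neighbours in the link of that vertex. So $\aut(X(\Ga))$ permutes the panels. It therefore acts on the quasi-median graph of Example~\ref{standard}, and hence on the sector space $Q$. The induced maps $S_w\to S_{gw}$ are isomorphisms of trees, so $n\circ\ell$ is preserved.

Let $H$ be a uniform lattice. It acts geometrically on $Q$. If $n(a)=1$, then $S_w$ is a line. If $n(a)\ge2$, then the link of $a$ in $\Ga$ is a clique because there is no induced 4-cycle, and $G_{lk(a)}$ is free abelian. In either case one factor of $Q_w$ has polynomial growth. By Lemma~\ref{reducible}, $R_wK_w$ has finite index in $H_w$. Then $R_w$ acts properly and cocompactly on a tree, so it is finitely generated and virtually free. Thus the action is reducible.

Take $H'$ and $\ell'$ from Theorem~\ref{labelling}, and let $b=\ell'(w)$. The group induced by $H'_w$ on the tree $S_w$ is torsion free and acts freely and cocompactly. The quotient is a finite $2n(b)$-regular graph, possibly with loops and multiple edges. By Petersen's 2-factor theorem, it covers a wedge of $n(b)$ circles. Lifting this covering gives a simply transitive right action of $G_b$ on $S_w$. This action commutes with $H'_w$, and the standard generators and their inverses move each vertex to its neighbours. Make this choice for one wall in each $H'$-orbit and translate.

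By Lemma~\ref{develop}, we obtain a new simply transitive right action of $G$ on $Q$ which commutes with $H'$. An orbit map $\phi:G\to Q$ for this action is an automorphism of the 1-skeleton of $X(\Ga)$, so it extends to an element of $\aut(X(\Ga))$. The group $\phi^{-1}H'\phi$ commutes with right multiplication, so it is a subgroup of $G$. It has finite index because it is cocompact.
\end{proof}

\section{Central extensions and failure of commensurability}\label{sec failure}
Let $\Ga$ be the cone over the 5-cycle $C_5$. It has no induced 4-cycle, and it satisfies condition (2) of Theorem~\ref{main} at every vertex except the cone point. It is also of type II in the sense of \cite{H25}, so every RAAG quasi-isometric to $G(\Ga)$ is commensurable to it. A standard construction shows that this does not extend to other groups.

\begin{prop}\label{wheel}
The group $G(\Ga)=\Z\times G(C_5)$ is not rigid.
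\end{prop}

\begin{proof}
Let $\Sigma\subset[0,1]^5$ be the union of the squares whose two directions are adjacent in $C_5$. It is a closed orientable surface of genus 5, and it maps to the Salvetti complex of $G(C_5)$ by a local isometry (compare \cite{SDS}). By \cite{HW}, a finite index subgroup $G'\le G(C_5)$ retracts onto $\pi_1(\Sigma)$.

Let $E$ be the fundamental group of the unit tangent bundle of $\Sigma$. It is a central extension of $\pi_1(\Sigma)$ by $\Z$ whose Euler class is bounded. Let $H$ be its pull-back under the retraction. By \cite{Ger}, $H$ is quasi-isometric to $\Z\times G'$, and hence to $G(\Ga)$.

The group $H$ contains $E$. In a finitely generated subgroup of a RAAG, a central $\Z$ is virtually a direct factor \cite[Theorem II.6.12]{BH}. This fails in every finite index subgroup of $E$, because the Euler number remains non-zero in finite covers. So no finite index subgroup of $H$ embeds in a RAAG.
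\end{proof}

\end{document}
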